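# Automorphic induction of regular Hecke characters over an arbitrary number field

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $F$ be a number field, $K$ an extension of degree $n$, and $\chi$ a Hecke character of $K$. Langlands' reciprocity conjecture predicts an automorphic representation $\pi$ of $GL(n,\mathbf A_F)$ such that $L(s,\pi)=L(s,\chi)$, as Euler products over the places of $F$. This is known for every $\chi$ when $K/F$ is a tower of cyclic extensions [AC], when $n=3$ [JPS], and when $K/F$ is quartic with group $A_4$ [W]. For a general extension with solvable Galois closure it is open.

Suppose $\chi$ is algebraic and *regular*, meaning that the induced representation has distinct Hodge–Tate weights. Harris [H] constructed $\pi$ for solvable extensions of CM fields, assuming conjugate self-duality and a local condition. His construction is a step in the proofs of the local Langlands conjecture in [HT] and [He1]. It rests on the Galois representations attached to automorphic forms. With those of [HLTT] and [Sch], it applies to all regular $\chi$ when $F$ is totally real or CM. Over a general number field no such Galois representations are available.

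Our main theorem (Theorem 5.1) states that **$\pi$ exists for every number field $F$, every $K/F$ with solvable Galois closure, and every regular algebraic $\chi$**. Consequently, over any number field, the Fontaine–Mazur–Langlands conjecture holds for representations with solvable image and distinct Hodge–Tate weights. The correspondence is obtained in both directions (Corollary 5.2).

The obstacle is the following. Let $E/F$ be cyclic of prime degree $\ell$, and suppose the problem solved over $E$. By [AC] the solution descends to a cuspidal representation $\pi$ over $F$. But at a place inert in $E$ one knows only the $\ell$-th powers of the Satake parameters of $\pi$. A priori the missing roots of unity could vary arbitrarily with the place. Harris determines them from the Galois representation attached to $\pi$.

We determine them by letting $\chi$ vary. The descents belonging to the twists $\chi\psi$, with $\psi$ of finite order, all occur in the cohomology of arithmetic manifolds. A patching argument places them in one-parameter $p$-adic families, along which the roots of unity are constant (§3). It follows that these descents have $L$-functions $L(s,\varepsilon\chi\psi)$, where $\varepsilon$ is a multiplicative function on the ideals of $K$ that does not depend on $\psi$. We then prove a converse theorem for $GL(1)$ that uses only twists of finite order (§4). It shows that $\varepsilon=1$ for one of the $\ell$ descents.

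The inductive scheme of §1 is that of [H]. The auxiliary primes of §2 are those of Taylor and Wiles [TW]. The patching of complexes is due to Calegari and Geraghty [CG], and we use it in the form given by Khare and Thorne [KT], though without any deformation ring. Moduli at which the units have small image, needed in §4, were introduced in the study of twisted $L$-functions by Rohrlich [R].

The theorem says nothing about non-regular characters, in particular about characters of finite order when $n>1$. Its scope is discussed further in §6.

## Notation

Number fields are subfields of $\mathbf C$. For each prime $p$ we fix an isomorphism $\mathbf C\cong\overline{\mathbf Q}_p$. If the Hecke character $\chi$ of $K$ is unramified at the prime $w$, then $\chi(w)$ is its value on a uniformizer.

We call $\chi$ *algebraic* if $\chi(z)=\prod_\tau\tau(z)^{-a(\tau)}$ on the identity component of $K_\infty^\times$. Here $\tau$ runs over the embeddings $K\to\mathbf C$ and $a(\tau)\in\mathbf Z$. The sum $a(\tau)+a(\bar\tau)$ is then independent of $\tau$ [We]. We call $\chi$ *$K/F$-regular*, or simply *regular*, if it is algebraic and $a(\tau)\ne a(\tau')$ whenever $\tau\neq\tau'$ agree on $F$.

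Let $\rho(\chi)$ be the representation of the Weil group of $F$ induced from $\chi$. Suppose it is unramified at $v$. For $w\mid v$, let $f_w$ be the residue degree and let $B_w=B_w(\chi)$ be the set of roots of $X^{f_w}-\chi(w)$. The Frobenius eigenvalues of $\rho(\chi)$ at $v$ form the multiset $B_v=\bigsqcup_{w\mid v}B_w$.

The multiset of Satake parameters of $\pi_v$ is denoted $A_v(\pi)$, and $\mathrm{rec}$ is the local Langlands correspondence. For a multiset $A$ we write $zA=\{za\}$ and $A^\ell=\{a^\ell\}$. Strong multiplicity one always refers to isobaric representations [JS].

## 1. Cyclic descent.

Let $L/F$ be a solvable Galois extension containing $K$, and let $\chi$ be regular.

**Definition 1.1.** A cuspidal representation $\pi$ of $GL(n,\mathbf A_F)$ is an *automorphic induction* of $\chi$ if

(a) $\mathrm{rec}(\pi_v)\cong\rho(\chi)_v$ for almost all $v$;

(b) for every $v$, these two parameters become isomorphic over the completions of $L$ above $v$.

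**Lemma 1.2.** *If $\pi$ is an automorphic induction of $\chi$, then $L(s,\pi_v)=L(s,\rho(\chi)_v)$ for all $v$. Moreover, $\mathrm{rec}(\pi_v)\cong\rho(\chi)_v$ if $v$ is archimedean or $\rho(\chi)_v$ is unramified.*

*Proof.* We may assume $n>1$. Then $a$ is not constant, so $K$ is totally imaginary. Write $\rho=\rho(\chi)$. At a real place, regularity shows that no character of $\rho_v|_{\mathbf C^\times}$ is invariant under conjugation. Thus $\rho_v$ is determined by this restriction, and (b) settles all archimedean places.

The rest is a standard argument. Twist so that $\chi$ is unitary. By (b), all the parameters have bounded image and trivial monodromy. Fix a finite place $v$. Choose a Hecke character of finite order that is trivial at $v$, and so ramified at the other places where (a) fails that the twisted $L$-factors there equal $1$. Dividing the two twisted functional equations gives
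$$\frac{L(s,\pi_v)}{L(s,\rho_v)}=ae^{bs}\,\frac{L(1-s,\check\pi_v)}{L(1-s,\check\rho_v)}.$$
The zeros and poles of the left side have real part $0$, and those of the right side have real part $1$. So there are none, and the left side is $1$. If $\rho_v$ is unramified, the $L$-factor has degree $n$ and determines $\mathrm{rec}(\pi_v)$. ∎

(1.3) Let $E/F$ be cyclic of prime degree $\ell$, and let $\eta$ be a Hecke character of order $\ell$ defining it. We use the following results of [AC, III.4.2, III.5.1, III.6.2]; see also [HT, VII.2.6] and [He2].

- Base change and automorphic induction exist for isobaric representations. At every place they correspond to restriction and induction of parameters.
- If $\Pi$ is cuspidal over $E$ and not $Gal(E/F)$-invariant, its induction is cuspidal. Every cuspidal representation with non-cuspidal base change arises in this way.
- If $\Pi$ is cuspidal and invariant, the isobaric representations with base change $\Pi$ are $\ell$ distinct cuspidal representations $\pi\otimes\eta^j$.

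We shall argue by induction on $[L:F]$. **Until the end of §3 we assume that automorphic inductions exist for all regular data $(L,K,F,\chi)$ with smaller $[L:F]$. We also assume that $n>1$, and that $E\subset L$ is cyclic of prime degree $\ell$ over $F$, with $E\not\subset K$.**

The character $\chi\circ N_{KE/K}$ is $KE/E$-regular and induces $\rho(\chi)|_{W_E}$. Its automorphic induction $\Pi(\chi)$ is $Gal(E/F)$-invariant, by strong multiplicity one. The $\ell$ representations with base change $\Pi(\chi)$ will be called the *descents of $\chi$*. They all satisfy 1.1(b). A descent is *exact* if it satisfies 1.1(a).

(1.4) Let $F'/F$ be solvable Galois and linearly disjoint from $L$. Then $\chi'=\chi\circ N_{KF'/K}$ is $KF'/F'$-regular. By strong multiplicity one and (1.3), base change to $F'$ is a bijection from the descents of $\chi$ to those of $\chi'$.

Call a place of $F$ *split* if it splits completely in $L$, and *inert* if it is inert in $E$. Call a character of $K$ *admissible* if it is ramified only above split places. Consider the condition

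(U) $F$ is totally imaginary, $L/F$ is unramified, and all places dividing $n!$ are split.

**Lemma 1.5.** *If exact descents exist whenever (U) holds and $\chi$ is admissible, then they always exist.*

*Proof.* Let $S$ consist of the archimedean places, those dividing $n!$, and those above which $L$ or $\chi$ ramifies. Let $\Sigma$ be a finite set of places disjoint from $S$. By [CHT, Lemma 4.1.2], a solvable Galois extension $F'/F$, linearly disjoint from $L$, can be found with prescribed completions at finitely many places. We require $F'$ to be totally imaginary, to be totally split at $\Sigma$, and to have completions at $S$ containing those of $L$.

Then (U) holds over $F'$ and $\chi'$ is admissible. By (1.4) and Lemma 1.2, some descent $\pi$ of $\chi$ has $A_v(\pi)=B_v$ for all $v\in\Sigma$. There are only $\ell$ descents, so one of them works for every $\Sigma$. ∎

**For the rest of §§1–3 we assume (U), and all characters are admissible.** A descent $\pi$ of $\chi$ then has $\mathrm{rec}(\pi_v)=\bigoplus_{w\mid v}\chi_w$ at the split places. At any other place $\pi_v$ is unramified, and Lemma 1.2, applied to $\Pi(\chi)$, gives
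$$A_v(\pi)^\ell=B_v^\ell\ \text{ if $v$ is inert},\qquad A_v(\pi)=B_v\ \text{ otherwise}.\tag{1.6}$$

**Definition 1.7.** Let $\Sigma$ be a set of finite places above which $\chi$ is unramified. A *pattern* for $\chi$ on $\Sigma$ is a family $A=(A_w)$ of multisets, indexed by the places of $K$ above $\Sigma$, with $A_w^\ell=B_w^\ell$ above inert places and $A_w=B_w$ above the others. It is *realized* if some descent $\pi$ has $A_v(\pi)=\bigsqcup_{w\mid v}A_w$ for all $v\in\Sigma$. We say that $\chi$ is *separated* on $\Sigma$ if, for each $v\in\Sigma$, the $B_w^\ell$ with $w\mid v$ are pairwise disjoint.

On a finite set $\Sigma$ there are finitely many patterns. By (1.6), every descent realizes one. The group $\mathbf Z/\ell$ acts on patterns by $A_w\mapsto\eta(v)^jA_w$, and it preserves the set of realized patterns. If $\chi$ is separated, a descent realizes only one pattern, so *the realized patterns form a single orbit*.

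Let $\psi$ have finite order prime to $n!$ and be unramified above $\Sigma$. Let $\psi(w)^{1/f_w}$ denote the unique root of order prime to $n!$. Then
$$A\mapsto\psi A=\big(\psi(w)^{1/f_w}A_w\big)$$
is an equivariant bijection from the patterns for $\chi$ to the patterns for $\chi\psi$.

## 2. Characters with auxiliary ramification.

A prime $p$ is *good* if it is unramified in $L$ and does not divide $2\cdot n!\cdot[L:F]$.

**Definition 2.1.** Let $\chi$ be regular.

(a) A split finite place $u\nmid p$ is *auxiliary* for $(\chi,p)$ if $Nu\equiv1\pmod p$, if $\chi$ is unramified above $u$, and if the $\chi(w)$, $w\mid u$, are distinct in $\overline{\mathbf F}_p$. If such a place exists, $\chi$ is *$p$-generic*.

(b) $\chi$ is in *general position* if there are a prime $r>n$, a split place $u_1$ of residue characteristic $>n$, and a unit $x\in F_{u_1}^\times$, such that the $\chi_w(x)$, $w\mid u_1$, are distinct $r$-th roots of unity.

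**Lemma 2.2.** (a) *If $\chi$ is in general position, it is $p$-generic for all $p\ne r$ with $u_1\nmid p$.*

(b) *Every regular $\chi$ is $p$-generic for all sufficiently large $p$ that split completely in $L$.*

*Proof.* Each $F$-embedding $\tau:K\to L$ gives a character of $L$, by composing $\chi$ with the norm along $\tau$. Let $\bar\chi_\tau$ be the associated mod $p$ character of $Gal(\overline L/L)$. By Chebotarev's theorem, $\chi$ is $p$-generic if and only if the $\bar\chi_\tau(g)$ are distinct for some $g\in Gal(\overline L/L(\mu_p))$.

In case (a), take for $g$ an element of inertia above $u_1$ corresponding to $x$.

In case (b), the inclusion $L\subset\mathbf C$ and its conjugate define two primes above $p$. Take inertia elements $g_1,g_2$ at these primes that act on $\mu_p$ by the same primitive root $\alpha$. Then $g=g_1g_2^{-1}$ fixes $\mu_p$, and
$$\bar\chi_\tau(g)=\alpha^{\pm(a(\tau)-a(\bar\tau))},$$
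with a sign independent of $\tau$. The exponents are distinct by regularity, so the values are distinct for large $p$. ∎

Write $C_K=\mathbf A_K^\times/K^\times$.

**Lemma 2.3.** *Let $\mathcal T$ be either the set of split finite places prime to $p$, or the set of auxiliary places of a $p$-generic character. In either case, any finite subset may be removed. Let $\Sigma$ be a finite set of finite places, disjoint from $\mathcal T$.*

(a) *If $\Sigma$ is prime to $p$, there is a homomorphism $C_K\to\mathbf Z/p^s$, unramified outside $\mathcal T$, with arbitrarily prescribed values at the primes above $\Sigma$.*

(b) *If $p$ is good and $s\ge k$, every unramified homomorphism $C_K\to\mathbf Z/p^k$ lifts to a homomorphism $C_K\to\mathbf Z/p^s$ unramified outside $\mathcal T$.*

(c) *If $p$ is good, there is a Hecke character of order dividing $p$, unramified outside $\Sigma\cup\mathcal T$, with arbitrarily prescribed components of order dividing $p$ above $\Sigma$.*

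*Proof.* Let $m>1$ be a power of $p$. We first find a finite set $Q\subset\mathcal T$ with the following property.

$(*)$ If $a\in K^\times$ has valuation divisible by $m$ outside $\Sigma$ and is a local $m$-th power above $Q$, then $a$ is an $m$-th power in $L(\mu_m)$.

The valuation condition defines a finite subgroup of $K^\times/K^{\times m}$. Let $a$ belong to it and not be an $m$-th power in $L(\mu_m)$. The field $L(\mu_m,a^{1/m})$ is a $p$-extension of $L(\mu_p)$, whereas the $\bar\chi_\tau$ have order prime to $p$. So some $g$ fixes $L(\mu_m)$, moves $a^{1/m}$, and, in the second case, has distinct $\bar\chi_\tau(g)$. By Chebotarev's theorem there is a place of $\mathcal T$ above which $a$ is not everywhere an $m$-th power. Doing this for each $a$ gives $Q$.

If $p$ is good, the conclusion of $(*)$ implies $a\in K^{\times m}$. Indeed, $Gal(L(\mu_m)/L)=(\mathbf Z/m)^\times$ has no cohomology in $\mu_m$, and $[L:K]$ is prime to $p$.

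Let $C$ be the ray class group of $K$ modulo the product of the primes above $Q$.

For (a), take $m=p^s$. Suppose an ideal supported above $\Sigma$ is an $m$-th power in $C$. It equals $\mathfrak b^m(a)$ with $a$ as in $(*)$. Since $L(\mu_m)/K$ is unramified above $\Sigma$, its exponents are divisible by $m$. So the primes above $\Sigma$ are a basis of a free $\mathbf Z/m$-submodule of $C/C^m$, and (a) follows.

For (b), take $m=p^{s-k}$. It suffices to show that an unramified character is trivial on $C[m]$, since it is then an $m$-th power in the dual of $C$. If $\mathfrak b^m=(a)$ with $a\equiv1$ above $Q$, then $a\in K^{\times m}$. Hence $\mathfrak b$ is principal, as required.

For (c), take $m=p$. Let $D$ be the quotient of $C_K/C_K^p$ by the local units outside $\Sigma\cup Q$. By $(*)$, the map $\prod_{w\mid\Sigma}K_w^\times/K_w^{\times p}\to D$ is injective, so its characters extend to $D$. ∎

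(2.4) Let $\Sigma$ be a finite set of inert places, and let finitely many regular characters $\chi_i$ be given. Let $r$ be a large prime. Suppose $\lambda$ has order dividing $r$, and that for each $v\in\Sigma$ the numbers $\lambda(w)^{1/f_w}$, $w\mid v$, are distinct. Such a $\lambda$ exists by Lemma 2.3(c). Then all the $\chi_i\lambda$ are separated on $\Sigma$. Indeed, for large $r$, no quotient of two elements of $B_v(\chi_i)^\ell$ is a primitive $r$-th root of unity.

## 3. Descents in $p$-adic families.

Fix a regular character $\chi$ and a prime $p$. For a neat open compact subgroup $U\subset GL(n,\mathbf A_{F,f})$, put
$$Y_U=GL(n,F)\backslash GL(n,\mathbf A_F)/U\,K_\infty\mathbf R_{>0},$$
where $K_\infty$ is a maximal compact subgroup. We need three standard facts.

(i) There is an algebraic coefficient system $V$, depending only on the infinity type of $\chi$, with the following property. If $\pi$ is a descent of a finite order twist of $\chi$, then the $U$-invariants of $(\pi\otimes|\det|^{(n-1)/2})_f$ embed in $H^*(Y_U,V)$ as a Hecke module [C, §3.5].

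(ii) Every system of spherical Hecke eigenvalues in $H^*(Y_U,V)$ is that of $\sigma\otimes|\det|^{(n-1)/2}$ for an isobaric automorphic $\sigma$ ([Fr], [La]). We then say that $\sigma$ *occurs*.

(iii) Let $\mathcal O$ be the ring of integers of a sufficiently large finite extension of $\mathbf Q_p$, with residue field $\mathbf F$, and fix a $U$-stable lattice $V_{\mathcal O}$. If $U_1\subset U_0\subset U$, with $U_1$ normal in $U_0$, then $R\Gamma(Y_{U_1},V_{\mathcal O})$ is a perfect complex of $\mathcal O[U_0/U_1]$-modules. Its derived coinvariants are $R\Gamma(Y_{U_0},V_{\mathcal O})$. The Hecke operators used below act compatibly on these complexes in the derived category, those above $p$ after multiplication by a power of $p$ ([KT, §6], [A, §2.1]).

Fix a finite set $S$ of split places, containing those above which $\chi$ ramifies. Take $U$ neat and maximal outside $S$. Take it small enough at $S$ that the descents of all twists of $\chi$ unramified above $S$ have fixed vectors there. For $v\notin S$, we scale the usual operators $T_{v,i}$ by powers of $Nv$, so that their eigenvalue $T_{v,i}(\sigma)$ is the $i$-th elementary symmetric function of $A_v(\sigma)$.

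Let $\Lambda=\mathcal O[[T]]$ and $\Lambda_s=\Lambda/((1+T)^{p^s}-1)=\mathcal O[\mathbf Z/p^s]$. A subscript $z$ denotes specialization at $1+T=z$.

**Lemma 3.1.** *Let $Q$ be a finite set of auxiliary places outside $S$, and let $\varphi:C_K\to\mathbf Z/p^s$ be unramified outside $Q$. Let $t$ be a linear combination of the $T_{v,i}$, $v\notin S\cup Q$, that acts integrally. There is a complex $M$ of free $\Lambda_s$-modules, with an endomorphism $t$, such that:*

(a) *$M$ lies in degrees $0,\dots,\dim Y_U$, and its total rank is at most $\dim H^*(Y_U,V_{\mathbf F})$.*

(b) *If $z\in\mu_{p^s}$ and $\pi$ is a descent of $\chi z^{\varphi}$, then $t(\pi)$ is an eigenvalue of $t$ on $H^*(M_z)[1/p]$.*

(c) *Suppose $z^\varphi$ is unramified, $P\in\mathcal O[X]$, and $P(t)=0$ on $R\Gamma(Y_U,V_{\mathcal O})$. Then $P(t)$ is homotopic to zero on $M_z$.*

*Proof.* Obtain $U_0$ and $U_1$ from $U$ by taking, at each $u\in Q$, the Iwahori subgroup and its pro-unipotent radical. Number the places $w_1,\dots,w_n$ above each $u$. This identifies $\Delta=U_0/U_1$ with the product of the multiplicative groups of the residue fields of $K$ above $Q$. So $\varphi$ defines a homomorphism $\mathcal O[\Delta]\to\Lambda_s$. Put
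$$C=R\Gamma(Y_{U_1},V_{\mathcal O})\otimes^{\mathbf L}_{\mathcal O[\Delta]}\Lambda_s .$$

Let $\mathsf U_{u,i}$ be the double coset of $\mathrm{diag}(\varpi_u1_i,1_{n-i})$. These operators commute with each other, with $\Delta$, and with $t$. They generate a finite $\Lambda_s$-algebra of endomorphisms of $C$. Let $e$ be the idempotent that cuts out the part where
$$\mathsf U_{u,i}\equiv\chi(w_1)\cdots\chi(w_i)\quad\text{for all }u,i,$$
modulo the maximal ideal. Let $M$ be a minimal free complex representing $eC$.

Let $\pi$ be as in (b). Then $\pi_u$ is the irreducible principal series attached to the characters $(\chi z^\varphi)_{w_j}$. Its Jacquet module provides a vector fixed by the pro-unipotent radical, on which the diagonal units act by $z^\varphi$. After the twist in (i), $\mathsf U_{u,i}$ acts on this vector by an integral power of $Nu$ times $\prod_{j\le i}(\chi z^\varphi)_{w_j}(\varpi_u)$. Since $Nu\equiv z\equiv1$, the vector lies in the image of $e$. This proves (b).

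Since $Nu\equiv 1$, the Iwahori–Hecke algebra at $u$ over $\mathbf F$ is $\mathbf F[\mathbf Z^n\rtimes S_n]$. Let $H=H^*(Y_{U_0},V_{\mathbf F})$. Then $eH$ is the generalized eigenspace of a character of $(\mathbf Z^n)^Q$. That character has trivial stabilizer in $S_n^Q$, because the places are auxiliary. The trace to $Y_U$, followed by pullback, acts on $H$ by the sum of the elements of $S_n^Q$. Each non-trivial element carries $eH$ into a different generalized eigenspace. Hence the composite
$$eR\Gamma(Y_{U_0},V_{\mathcal O})\longrightarrow R\Gamma(Y_U,V_{\mathcal O})\longrightarrow eR\Gamma(Y_{U_0},V_{\mathcal O})$$
induces the identity on $eH$, and is therefore an isomorphism. Both arrows commute with $t$.

Now (a) holds because the total rank of $M$ is $\dim eH$. In (c), the complex $M_z$ represents $eR\Gamma(Y_{U_0},V_{\mathcal O})\otimes\mathcal O[z]$, on which $P(t)$ vanishes by the retraction just constructed. ∎

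**Proposition 3.2.** *Let $\varphi:C_K\to\mathbf Z/p^k$ be unramified. Every finite set $\Sigma_0$ of inert places lies in a finite set $\Sigma$, disjoint from $S$ and with $\Sigma-\Sigma_0$ prime to $p$, that has the following property.*

*Suppose that for infinitely many $s$ we are given lifts $\varphi_s:C_K\to\mathbf Z/p^s$ of $\varphi$, ramified only above auxiliary places outside $S\cup\Sigma$. Suppose that for each $w$ above $\Sigma$, the values $\varphi_s(w)$ tend $p$-adically to $f_wc_w$, with $c_w\in\mathbf Z_p$. Then there is a pattern $A$ for $\chi$ on $\Sigma$ such that, for every $z\in\mu_{p^k}$, the pattern $(z^{c_w}A_w)$ for $\chi z^\varphi$ is realized.*

*Proof.* Finitely many $\sigma$ occur in $H^*(Y_U,V)$. Let $z\in\mu_{p^k}$, and suppose $\sigma$ is not a descent of $\chi z^\varphi$. Then its base change differs from $\Pi(\chi z^\varphi)$. By strong multiplicity one, the relation (1.6) between $\sigma$ and $\chi z^\varphi$ fails at infinitely many $v$. We form $\Sigma$ by adding to $\Sigma_0$ one such place for each pair $(\sigma,z)$.

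For a pattern $A$ and $|z-1|_p<1$, put $A_v(z)=\bigsqcup_{w\mid v}z^{c_w}A_w$. For a linear combination $t$ of the $T_{v,i}$, $v\in\Sigma$, let $t_A(z)$ be the same combination of the elementary symmetric functions of the $A_v(z)$. Choose the coefficients of $t$ in $\mathbf Z$, avoiding finitely many hyperplanes, so that
$$t_A(z)=t(\sigma)\ \Longrightarrow\ A_v(z)=A_v(\sigma)\text{ for all }v\in\Sigma,\tag{3.2.1}$$
for all $A$, all $z\in\mu_{p^k}$, and all $\sigma$ that occur.

After multiplying $t$ by a power of $p$ and enlarging $\mathcal O$, we may assume that $t$ acts integrally and that every $t_A$ lies in $\Lambda$. Let $P$ be the characteristic polynomial of $t$ on $H^*(Y_U,V)$, multiplied by a power of $p$ so that $P(t)=0$ on $R\Gamma(Y_U,V_{\mathcal O})$.

Let $M_s$ be the complex attached to $\varphi_s$ by Lemma 3.1. Lift the matrices of its differential and of $t$ to $\Lambda$. By 3.1(a) and the compactness of $\Lambda$, we may pass to a subsequence along which the ranks are constant and the matrices converge. The limit is a finite free complex $M$ over $\Lambda$, with an endomorphism $t$.

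The number $t_A(z)$ is an eigenvalue of $t$ on $H^*(M_z)[1/p]$ exactly when the cone of $t-t_A$, specialized at $z$, is not acyclic after inverting $p$. This condition is the vanishing of finitely many polynomials in the matrix entries.

Fix $z\in\mu_{p^\infty}$. For large $s$, a descent of $\chi z^{\varphi_s}$ has Satake parameters $A_v(z)$ on $\Sigma$, for some pattern $A$. One $A$ serves for infinitely many $s$. By 3.1(b) and passage to the limit, $t_A(z)$ is an eigenvalue of $t$ on $H^*(M_z)[1/p]$.

Some $A$ arises in this way for infinitely many $z$. A non-zero element of $\Lambda$ has only finitely many zeros. So for this $A$, the number $t_A(z)$ is an eigenvalue on $H^*(M_z)[1/p]$ for *every* $z$.

Now let $z\in\mu_{p^k}$. By 3.1(c) and compactness, $P(t)$ is homotopic to zero on $M_z$. Hence $t_A(z)=t(\sigma)$ for some $\sigma$ that occurs. By (3.2.1), $\sigma$ has Satake parameters $A_v(z)$ on $\Sigma$. By the choice of $\Sigma$, it is a descent of $\chi z^\varphi$. ∎

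**Lemma 3.3.** *Let $p$ be good and $\chi$ be $p$-generic. Let $\psi$ have $p$-power order and be unramified above $p$. On any finite set $\Sigma_0$ of inert places there is a pattern $A$ for $\chi$ such that $A$ and $\psi A$ are both realized.*

*Proof.* By the Grunwald–Wang theorem [AT, X], there is a cyclic extension $F'/F$ of $p$-power degree with the following behaviour. It is totally split at $\Sigma_0$, above $p$, and at one auxiliary place. At each $v$ above which $\psi$ ramifies, its ramification index is the $p$-part of $Nv-1$.

This extension is linearly disjoint from $L$. Our hypotheses persist over $F'$, and $\psi$ becomes unramified. So by (1.4) we may assume $\psi=z_0^\varphi$, with $\varphi:C_K\to\mathbf Z/p^k$ unramified and $z_0\in\mu_{p^k}$.

Take $\Sigma$ as in Proposition 3.2 and lifts $\varphi_s$ as in Lemma 2.3(b). Along a subsequence the $\varphi_s(w)$ converge. The limits have the form $f_wc_w$, since $p>n$. As $z_0^{c_w}=\psi(w)^{1/f_w}$, it remains to take $z=1$ and $z=z_0$ in the proposition. ∎

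**Proposition 3.4.** *Let $\chi$ be in general position. Let $N$ be the product of $r$, the residue characteristic of $u_1$, and the primes that are not good. Let $\mathcal Y$ be the group of admissible, tamely ramified characters of finite order prime to $N$ that are unramified above $u_1$.*

*There is a function $\varepsilon$ from the primes of $K$ to $\mu_\ell$, equal to $1$ at the primes that split in $KE$, with the following property. For each $\psi\in\mathcal Y$, some descent $\pi_\psi$ of $\chi\psi$ satisfies*
$$\prod_{a\in A_v(\pi_\psi)}(X-a)=\prod_{w\mid v}\big(X^{f_w}-\varepsilon(w)\chi(w)\psi(w)\big)\quad\text{for all inert }v.$$

*Proof.* Every $\chi\psi$, $\psi\in\mathcal Y$, is in general position.

We first find a single pattern that serves for all $\psi$. Let $\Sigma$ be a finite set of inert places, and let $\mathcal Y_0\subset\mathcal Y$ be a finite subgroup. Let $\mathcal R(\psi)$ be the set of patterns $A$ for $\chi$ on $\Sigma$ such that $\psi A$ is realized. It is a union of orbits of $\mathbf Z/\ell$. By Lemmas 2.2(a) and 3.3, $\mathcal R(\psi)$ meets $\mathcal R(\psi')$ whenever $\psi'/\psi$ has prime power order.

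By (2.4), choose $\lambda\in\mathcal Y$, of order dividing a large prime, such that $\chi\psi\lambda$ is separated on $\Sigma$ for all $\psi\in\mathcal Y_0$. Each $\mathcal R(\psi\lambda)$ is then a single orbit. Since $\mathcal Y_0$ is generated by elements of prime power order, these orbits all coincide. This common orbit meets every $\mathcal R(\psi)$, $\psi\in\mathcal Y_0$, and so is contained in it.

By compactness there is therefore a pattern $A$ on the set of all inert places such that every $\psi A$ is realized on every finite subset. Since $\chi\psi$ has only $\ell$ descents, one descent $\pi_\psi$ realizes all of $\psi A$.

Next we show that each $A_w$ is stable under multiplication by $\mu_{f_w}$. Fix $w_0$ above an inert place $v$, and let $p^k>1$ exactly divide $f=f_{w_0}$. Since $E\not\subset K$, there is an inert place $v_1\ne v$ with a divisor $w_1$ such that $f_{w_1}=1$. Choose $\lambda\in\mathcal Y$ with $\chi\lambda$ separated on $\Sigma_0=\{v,v_1\}$. As $p\le n$, the character $\chi\lambda$ is $p$-generic, and $\Sigma_0$ is prime to $p$ by (U).

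Apply Proposition 3.2 to $\chi\lambda$ and $\varphi=0$. Lemma 2.3(a) gives homomorphisms to $\mathbf Z/p^s$ with value $1$ at $w_0$ and value $0$ at the other primes above $\Sigma$. Let $\varphi_s$ be $f$ times these. They lift $\varphi=0$, and we have $c_{w_0}=1$ and $c_w=0$ for $w\ne w_0$.

Take $z=1$ and then $z=\zeta$, a generator of $\mu_{p^k}$. We obtain two realized patterns for the *same* character $\chi\lambda$. They differ only in that the component at $w_0$ is multiplied by $\zeta$. On $\Sigma_0$ they lie in one orbit, so they differ by some $\eta^j$. Their components at $w_1$ are the same singleton, so $j=0$. Thus the component at $w_0$ is stable under $\zeta$. Since $\lambda A$ lies in the same orbit on $\Sigma_0$, the multiset $A_{w_0}$ is stable under $\zeta$ as well.

It follows that $A_w$ is the set of roots of $X^{f_w}-\varepsilon(w)\chi(w)$ for some number $\varepsilon(w)$. The equality $A_w^\ell=B_w^\ell$ gives $\varepsilon(w)^\ell=1$. It also gives $\varepsilon(w)=1$ when $\ell\mid f_w$, that is, when $w$ splits in $KE$. Above the places that are not inert, put $\varepsilon(w)=1$. ∎

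## 4. A converse theorem for $GL(1)$.

This section is independent of the preceding ones. Let $K$ be totally imaginary. Let $\chi$ be a unitary Hecke character of conductor $\mathfrak f$, whose archimedean components are of the form $(z/|z|)^k$ and are not all trivial. Let $\varepsilon$ be a completely multiplicative function of absolute value $1$ on the ideals of $K$.

Fix an integer $N$ and a finite Galois extension $\Omega/\mathbf Q$ containing $K$. Let $\mathcal A$ be the set of primes of $K$ above rational primes that split completely in $\Omega$, with finitely many removed, including the divisors of $\mathfrak f$.

**Proposition 4.1.** *Suppose there is a constant $c$ with the following property. Let $\psi$ have finite order prime to $N$, and let its conductor be a product of distinct primes of $\mathcal A$. Then $L(s,\varepsilon\chi\psi)$, completed with the conductor and gamma factors of $\chi\psi$, is entire and bounded in vertical strips. It satisfies the usual functional equation, with root number $c$ times that of $\chi\psi$.*

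*Then either $\varepsilon(w)=1$ for all $w\nmid\mathfrak f$, or $L(s,\varepsilon)$ remains bounded as $s\to1^+$.*

We begin with the choice of moduli. Fix a prime $r_0\nmid N$, and put $M=Nr_0$. Enlarge $\Omega$ so that it contains $\mu_{r_0}$ and the $r_0$-th roots of every $a\in K^\times$ whose divisor is an $r_0$-th power.

Each $\mathfrak q\in\mathcal A$ is then the conductor of a character of order $r_0$. Indeed, suppose $b$ is not an $r_0$-th power modulo $\mathfrak q$. If $(b)=\mathfrak b^{r_0}(a)$ with $a\equiv1\pmod{\mathfrak q}$, then $b/a$ has an $r_0$-th root in $\Omega$, a contradiction. So $(b)$ is not an $r_0$-th power in the ray class group modulo $\mathfrak q$.

Let $\mathcal G(\mathfrak m)$ be the group of fractional ideals prime to $\mathfrak m$ whose ray class modulo $\mathfrak m$ is killed by a power of $M$. For $x=\mathfrak a/\mathfrak b$ in lowest terms, put $\mathrm{ht}(x)=N\mathfrak a\,N\mathfrak b$.

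**Lemma 4.2.** *For every $\kappa>0$ there is an infinite increasing sequence of products $\mathfrak m$ of distinct primes of $\mathcal A$, with the following properties. Each term is obtained from the preceding one by adjoining one prime. The prime factors of $\mathfrak m$ have norm $O(\log N\mathfrak m)$. Finally,*
$$\sum_{\substack{x\in\mathcal G(\mathfrak m)\\ 1<\mathrm{ht}(x)\le N\mathfrak m^{5/4}}}\frac{(1+\log\mathrm{ht}(x))^3}{\mathrm{ht}(x)^{1/2}}\le\kappa .$$

We defer the proof until after that of the proposition.

*Proof of Proposition 4.1.* Suppose $\varepsilon(\mathfrak c)\ne1$ for a prime $\mathfrak c\nmid\mathfrak f$. Remove $\mathfrak c$ from $\mathcal A$, and put $\gamma=\log N\mathfrak c$. Let $\mathfrak m$ run through the sequence of Lemma 4.2, with $\kappa$ sufficiently small in terms of $\mathfrak c$ and $\varepsilon(\mathfrak c)$. Put
$$Q=|d_K|\,N(\mathfrak{fm}),\qquad R=\log Q.$$
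All implied constants below are independent of $\mathfrak m$.

Let $\psi_0$ have order $r_0$ and conductor $\mathfrak m$. Let $\Psi$ be the group of ray class characters modulo $\mathfrak m$ of order prime to $M$. Its common kernel is $\mathcal G=\mathcal G(\mathfrak m)$. Every $\psi\in\psi_0\Psi$ has conductor exactly $\mathfrak m$ and order prime to $N$.

*A summation formula.* For such a $\psi$, put $D_\psi(s)=L(s,\varepsilon\chi\psi)L(s,\overline{\chi\psi})$. Let $G(s)$ be the product of the gamma factors of the two $L$-functions. The root number of $\chi\psi$ cancels, so $\Phi(s)=Q^sG(s)D_\psi(s)$ satisfies
$$\Phi(s)=c\,\overline{\Phi(1-\bar s)}.$$
Define
$$V(t)=\frac1{2\pi i}\int_{(1)}\frac{e^{z^2+zt}}{G(\frac12-z)}\,dz .$$
This is a real Schwartz function with $\int V\neq0$. Moving the contour shows that $V(t)\ll_Be^{-B|t|}$ for every $B$. Put
$$S_\psi(t)=\sum_{\mathfrak a,\mathfrak b}\frac{\varepsilon\chi\psi(\mathfrak a)\,\overline{\chi\psi}(\mathfrak b)}{N(\mathfrak{ab})^{1/2}}\,V(t-\log N(\mathfrak{ab})).$$
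Then
$$S_\psi(t)=\frac1{2\pi i}\int_{(1)}\Phi(\tfrac12+z)\,\frac{Q^{-1/2}\,e^{z^2+z(t-R)}}{G(\frac12+z)G(\frac12-z)}\,dz.$$
The functional equation now gives $S_\psi=S_\psi^\dagger$, where we write $f^\dagger(t)=c\,\overline{f(2R-t)}$.

*Averaging over $\psi$.* For $j=0,\pm1$, let $T_j$ be the mean of $\chi\psi(\mathfrak c)^{-j}S_\psi$ over $\psi_0\Psi$. Then
$$T_j=T_{-j}^\dagger.\tag{4.3}$$
Extracting the greatest common divisor $\mathfrak d$ of $\mathfrak a$ and $\mathfrak b$, we find
$$T_j(t)=\sum_{x\in\mathfrak c^j\mathcal G}\frac{\varepsilon(\mathfrak a_x)\,\chi\psi_0(x\mathfrak c^{-j})}{\mathrm{ht}(x)^{1/2}}\;m(t-\log\mathrm{ht}(x)).$$
Here $x$ is prime to $\mathfrak f$, $\mathfrak a_x$ is its numerator, and
$$m(t)=\sum_{(\mathfrak d,\mathfrak{fm})=1}\frac{\varepsilon(\mathfrak d)}{N\mathfrak d}\,V(t-2\log N\mathfrak d).$$

The function $m$ is bounded, and $m(t)\ll_Be^{Bt}$ for $t\le0$. There are $O(H^2)$ ideals of height at most $H$. So for $|t-R|\le R/10$, the terms with $\mathrm{ht}(x\mathfrak c^{-j})>N\mathfrak m^{5/4}$ contribute $O(Q^{-1})$.

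The remaining terms form a convolution $\mu_j*m$. Give measures on $\mathbf R$ the norm $\|\mu\|=\int(1+|t|)^3\,d|\mu|$. By Lemma 4.2, up to errors of norm $O_{\mathfrak c}(\kappa)$,
$$\mu_0=\delta_0,\qquad\mu_1=\varepsilon(\mathfrak c)e^{-\gamma/2}\delta_\gamma,\qquad\mu_{-1}=e^{-\gamma/2}\delta_\gamma .$$

Call a function $f$, depending on $\mathfrak m$, *negligible* if
$$f(t)\ll R^{-3}(1+|t-R|)^3\quad\text{for all }t.$$
Convolution with measures of bounded norm preserves this property. Let $\check\mu$ be the complex conjugate of the reflection of $\mu$. By (4.3), the bounded functions
$$\mu_0*m-\check\mu_0*m^\dagger\qquad\text{and}\qquad\mu_1*m-\check\mu_{-1}*m^\dagger$$
are $O(Q^{-1})$ for $|t-R|\le R/10$, hence negligible. Eliminating $m^\dagger$, we see that $\nu*m$ is negligible, where
$$\nu=e^{\gamma/2}(\check\mu_0*\mu_1-\check\mu_{-1}*\mu_0)=\varepsilon(\mathfrak c)\delta_\gamma-\delta_{-\gamma}+\nu_1,\qquad\|\nu_1\|=O_{\mathfrak c}(\kappa).$$

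*Inverting $\nu$ at low frequencies.* Let $g$ be a Schwartz function whose Fourier transform equals $1$ near $0$. For $b\ge1$, put $g_b(t)=b^{-1}g(t/b)$. The norm $\|\mu\|_b=\int(1+|t|/b)^3\,d|\mu|$ is submultiplicative. It is at most $\|\mu\|$, and is equivalent to it for fixed $b$. We have $\|g_b*(\delta_{\pm\gamma}-\delta_0)\|_b=O(1/b)$. Consider
$$\nu'=(\varepsilon(\mathfrak c)-1)\delta_0+g_b*\big(\varepsilon(\mathfrak c)(\delta_\gamma-\delta_0)-(\delta_{-\gamma}-\delta_0)\big)+\nu_1 .$$
For $b$ large and $\kappa$ small, the geometric series shows that $\nu'$ has a convolution inverse of bounded norm.

Fix a Schwartz function $h$ with $g_b*h=h$ and $\int h=1$. Then $\nu'*h=\nu*h$. Hence $h*m=\nu'^{-1}*h*\nu*m$ is negligible.

*Conclusion.* Define $m_\infty$ like $m$, but omitting the condition $(\mathfrak d,\mathfrak m)=1$. It does not depend on $\mathfrak m$, and $m_\infty=\beta*m$, where
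$$\beta=\sum_{\mathfrak e\mid\mathfrak m^\infty}\frac{\varepsilon(\mathfrak e)}{N\mathfrak e}\,\delta_{2\log N\mathfrak e}.$$
The primes dividing $\mathfrak m$ have norm $O(R)$, so
$$\|\beta\|\ll(\log R)^3\prod_{\mathfrak q\mid\mathfrak m}\big(1-N\mathfrak q^{-1+1/\log R}\big)^{-1}\ll(\log R)^{O(1)}.$$
Consecutive values of $R$ differ by $O(\log R)$. For each large $t$, choose the nearest one. We obtain
$$h*m_\infty(t)\ll t^{-3}(\log t)^{O(1)}.$$

Let $Z=h*V$, a Schwartz function with $\int Z\ne0$. For $0<\delta<1$ and $y\ge0$,
$$\int_0^\infty Z(t-y)e^{-\delta t}dt=e^{-\delta y}\int Z+O\big(\delta e^{-\delta y/2}+(1+y)^{-2}\big).$$
Take $y=2\log N\mathfrak d$, multiply by $\varepsilon(\mathfrak d)/N\mathfrak d$, and sum over $\mathfrak d$ prime to $\mathfrak f$. The left side becomes $\int_0^\infty h*m_\infty(t)e^{-\delta t}dt$, which is bounded. The error terms add up to $O(1)$. Hence $L(1+2\delta,\varepsilon)$ is bounded. ∎

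*Proof of Lemma 4.2.* We first construct a suitable set of primes. An upper bound sieve [HR, Chapter 3] shows that, for $k\le y^{1/2}$, the number of primes $q\le y$ with $(q-1)/k$ prime is $O(y/\phi(k)\log^2y)$. Summing over $k\le y^\theta$, as in [E], we see that the primes $q$ for which $q-1$ has a prime factor $>q^{1-\theta}$ have upper density $O(\theta)$.

Thus, for $\theta$ small and $C$ large, the primes $q$ with the following three properties have positive lower density:

- $q$ splits completely in $\Omega$;
- every prime factor of $q-1$ is at most $q^{1-\theta}$;
- the $M$-primary part of $q-1$ is at most $C$.

Fix integral representatives of the ideal classes of $K$. Discarding finitely many $q$, choose above each $q$ one prime of $\mathcal A$ that does not divide these representatives. Let $\mathfrak n_y$ be the product of the chosen primes with $q\le y$. Then $\log N\mathfrak n_y\asymp y$.

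The exponent of $(\mathcal O_K/\mathfrak n_y)^\times$ is at most $\exp(O(y^{1-\theta}))$. Its $M$-primary part has order at most $\exp(O(y/\log y))$. So the subgroup $\mathcal K_y$ generated by this part and the global units satisfies
$$|\mathcal K_y|=N\mathfrak n_y^{\,o(1)}.$$

We claim that
$$\#\{x\in\mathcal G(\mathfrak n_y):\mathrm{ht}(x)\le H\}\ll|\mathcal K_y|\,(1+H/N\mathfrak n_y)(\log2H)^2.\tag{4.4}$$
Write $x=\mathfrak a/\mathfrak b$ in lowest terms. Fix the class representatives $\mathfrak a_0,\mathfrak b_0$ for which $\mathfrak{aa}_0=(\alpha)$ and $\mathfrak{bb}_0=(\beta)$, and fix dyadic ranges $N\mathfrak a\asymp A$, $N\mathfrak b\asymp B$. With $d=[K:\mathbf Q]$, we may take all conjugates of $\alpha$ of size $\asymp A^{1/d}$, and all those of $\beta$ of size $\asymp B^{1/d}$. The residue of $\alpha/\beta$ modulo $\mathfrak n_y$ lies in a single coset of $\mathcal K_y$.

Fix this residue, and one pair $(\alpha',\beta')$ having it, with corresponding ideals $\mathfrak a',\mathfrak b'$. Then $\alpha\beta'-\alpha'\beta$ lies in $\mathfrak n_y$ and has conjugates $O((AB)^{1/d})$. Distinct elements of $\mathfrak n_y$ are at distance $\gg N\mathfrak n_y^{1/d}$, so this number takes $O(1+AB/N\mathfrak n_y)$ values. Two pairs giving the same value differ by $(\xi\alpha',\xi\beta')$, where $\xi\in\mathfrak a'^{-1}\cap\mathfrak b'^{-1}=\mathcal O_K$ has bounded conjugates. There are $O(1)$ such $\xi$. This proves (4.4).

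Let $\mathfrak m$ be the least common multiple of $\mathfrak n_y$ and a fixed modulus $\mathfrak m_0$. Given $H\le N\mathfrak m^{5/4}$, apply (4.4) to the first $\mathfrak n_{y'}$ with $y'\le y$ and $N\mathfrak n_{y'}\ge H$, or to $\mathfrak n_y$ if there is none. For large $y$, this shows that $\mathcal G(\mathfrak m)$ has $O(H^{1/4})$ elements of height at most $H$, with a constant independent of $\mathfrak m_0$. So there is an $H_0$, independent of $\mathfrak m_0$, such that the terms with $\mathrm{ht}(x)>H_0$ contribute at most $\kappa$ to the sum in the lemma.

It remains to choose $\mathfrak m_0$ so as to exclude the finitely many $x\ne1$ of height at most $H_0$. Some power of such an $x$ is a principal ideal $(\alpha)\neq(1)$. Choose a prime $r\nmid M[\Omega:\mathbf Q]$ such that $(\alpha)$ is not the $r$-th power of an ideal. The degree $[\Omega(\mu_r):K]$ is prime to $r$, so for no unit $u$ is $\alpha u$ an $r$-th power in $\Omega(\mu_r)$.

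For each class of $u$ modulo $r$-th powers, Chebotarev's theorem provides a prime of $\mathcal A$ modulo which $\alpha u$ is not an $r$-th power. Include these primes in $\mathfrak m_0$. The ray class of $(\alpha)$ then has order divisible by $r$, so $x\notin\mathcal G(\mathfrak m)$. ∎

## 5. The main theorem.

**Theorem 5.1.** *Let $F$ be any number field, and let $K/F$ be an extension of degree $n$ contained in a solvable Galois extension $L/F$. Every $K/F$-regular algebraic Hecke character $\chi$ of $K$ has an automorphic induction $\pi$, a cuspidal representation of $GL(n,\mathbf A_F)$. For every place $v$ of $F$,*
$$L(s,\pi_v)=\prod_{w\mid v}L(s,\chi_w).$$
*Moreover, $\mathrm{rec}(\pi_v)\cong\rho(\chi)_v$ whenever $v$ is archimedean or $\rho(\chi)_v$ is unramified.*

*Proof.* By Lemma 1.2, only existence has to be proved. We use induction on $[L:F]$, and may assume $n>1$. Choose $E\subset L$ cyclic of prime degree $\ell$ over $F$.

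Suppose first that $E\subset K$. Then $\chi$ has an automorphic induction $\Pi$ over $E$. By regularity, the archimedean exponents of $\Pi$ at two embeddings of $E$ that agree on $F$ are disjoint. So $\Pi$ is not $Gal(E/F)$-invariant, and its induction to $F$ is the required $\pi$, by (1.3).

Suppose now that $E\not\subset K$. We must find an exact descent. By Lemma 1.5, we may assume that (U) holds and that $\chi$ is admissible.

*Case 1: $\chi$ is in general position.* Take $\varepsilon$ and $\pi_\psi$ from Proposition 3.4, and extend $\varepsilon$ multiplicatively. At the places that are not inert, $\pi_\psi$ has the same parameter as $\rho(\chi\psi)$. Hence
$$L(s,\pi_\psi)=L(s,\varepsilon\chi\psi)\qquad(\psi\in\mathcal Y),$$
and $\pi_\psi$ has the conductor and gamma factors of $\rho(\chi\psi)$.

At an inert place $v$, both parameters are unramified. The quotient of their local constants is $\prod_{w\mid v}\varepsilon(w)^{d_v}$, where $d_v$ depends only on the additive character and is zero for almost all $v$. So the quotient of the global root numbers is independent of $\psi$.

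By [GJ], the hypotheses of Proposition 4.1 hold for $\varepsilon$ and the unitary twist of $\chi$, with any $\Omega\supset L$. Put $\eta_K=\eta\circ N_{K/F}$. Replacing $\pi_\psi$ by $\pi_\psi\otimes\eta^j$, we see that the hypotheses also hold for each $\varepsilon\eta_K^j$.

Now $\varepsilon$ takes values in $\mu_\ell$ and equals $1$ at the primes that split in the unramified extension $KE/K$. Comparing Euler factors gives
$$\prod_{j=0}^{\ell-1}L(s,\varepsilon\eta_K^j)=\zeta_{KE}(s).$$
Some factor on the left is therefore unbounded as $s\to1^+$. For this $j$, Proposition 4.1 gives $\varepsilon\eta_K^j=1$ away from the conductor of $\chi$. Taking $\psi=1$, the descent $\pi_1\otimes\eta^j$ is exact.

*Case 2: $\chi$ is arbitrary.* Let $\Sigma$ be a finite set of inert places. Choose a large good prime $r$ that splits completely in $L$. By Lemma 2.2(b), $\chi$ is $r$-generic. Choose a split place $u_1$ of residue characteristic $>n$, with $Nu_1\equiv1\pmod r$, above which $\chi$ is unramified.

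By Lemma 2.3(c) and (2.4), there is an admissible character $\lambda$ of order $r$, unramified above $r$, with two further properties. Its components above $u_1$ have distinct restrictions to the units, and $\chi\lambda$ is separated on $\Sigma$.

Then $\chi\lambda$ is in general position. Write $B=(B_w(\chi))$. By Case 1, $\lambda B$ is realized on $\Sigma$. By Lemma 3.3, there is a pattern $A$ such that both $A$ and $\lambda A$ are realized. Since $\chi\lambda$ is separated, $A$ lies in the orbit of $B$. So $B$ is realized on $\Sigma$.

This holds for every finite $\Sigma$, and $\chi$ has only $\ell$ descents. Hence one of them is exact. ∎

Fix a prime $p$. Let $\mathcal G_{\rm sol}(n,F)$ be the set of isomorphism classes of continuous irreducible representations $r:Gal(\overline F/F)\to GL(n,\overline{\mathbf Q}_p)$ with the following properties: $r$ has solvable image, is unramified almost everywhere, and is de Rham with distinct Hodge–Tate weights at each embedding of $F$.

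Let $\mathcal A_{\rm sol}(n,F)$ be the set of cuspidal $\pi$ such that $\pi\otimes|\det|^{(n-1)/2}$ is regular algebraic in the sense of [C], and such that some solvable base change of $\pi$ is an isobaric sum of Hecke characters.

**Corollary 5.2.** *For every number field $F$ there is a bijection $\mathcal G_{\rm sol}(n,F)\to\mathcal A_{\rm sol}(n,F)$ that matches Frobenius eigenvalues with Satake parameters at almost all places.*

*Proof.* Let $r\in\mathcal G_{\rm sol}(n,F)$. The Zariski closure of its image is reductive and solvable, so its identity component is a torus. Thus $r$ becomes a sum of characters over a solvable Galois extension $L/F$. These characters are distinct, since their Hodge–Tate weights are.

By Clifford theory, $r$ is induced from a de Rham character of a field $K\subset L$ of degree $n$ over $F$. This character comes from an algebraic Hecke character [Se, III], which is $K/F$-regular. Theorem 5.1 therefore defines the map. It is injective by Chebotarev's theorem.

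For surjectivity, let $\pi$ become a sum of characters over the solvable Galois extension $L$. We use induction on $[L:F]$; the case $L=F$ is class field theory. Let $E\subset L$ be cyclic of prime degree over $F$.

If $\pi_E$ is not cuspidal, then $\pi$ is induced from some $\Pi\in\mathcal A_{\rm sol}(n/\ell,E)$. We induce the Galois representation corresponding to $\Pi$. The result has distinct Hodge–Tate weights, and is therefore irreducible.

If $\pi_E$ is cuspidal, its Galois representation is irreducible and $Gal(E/F)$-invariant. It therefore extends to some $r\in\mathcal G_{\rm sol}(n,F)$. The representation $\pi'$ attached to $r$ has base change $\pi_E$. Hence $\pi=\pi'\otimes\eta^j$ for some $j$, and $\pi$ corresponds to $r\otimes\eta^j$. ∎

## 6. Remarks on arbitrary characters.

The infinity type of an algebraic Hecke character of $K$ is either constant or comes from the maximal CM subfield of $K$ [We]. So for $n>1$, regular characters exist only if $K=F\cdot K_0$ for some CM field $K_0$. Conversely, they exist for every such $K$. It suffices to pull back a character of $K_0$ whose infinity type is injective and satisfies $a(\bar\tau)=-a(\tau)$.

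For these extensions, $F$ is unrestricted, and $\chi$ may be multiplied by any character of $K$ of finite order. This gives a case of the weak form of Serre's conjecture with no hypothesis on the character.

**Corollary 6.1.** *Let $K=F\cdot K_0$, with $K_0$ a CM field, and suppose $K/F$ has solvable Galois closure. Let $\bar\chi:Gal(\overline K/K)\to\overline{\mathbf F}_p^\times$ be any continuous character. There is a cuspidal $\pi\in\mathcal A_{\rm sol}([K:F],F)$ whose Satake parameters reduce, at almost all places, to the Frobenius eigenvalues of $Ind_{K/F}\,\bar\chi$.*

*Proof.* Take any regular $\chi_0$. Multiply it by the Teichmüller lift of $\bar\chi/\bar\chi_0$, and apply Theorem 5.1. ∎

Regularity is what places the descents in the cohomology of $Y_U$. The integral structure of that cohomology is essential to §3, and we know no substitute for it when $\chi$ has finite order. The strong Artin conjecture for solvable groups is therefore not reached by this argument.
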